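# Stable finite-time blow-up for Navier–Stokes equations with frequency-dependent viscosity, up to the Lions exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\frac12<\alpha<\frac54$ we construct a smooth scalar symbol $m(\xi)\asymp|\xi|^{2\alpha}$ for which the unforced equation $\partial_tu+u\cdot\nabla u+\nabla p=-m(D)u$, $\operatorname{div}u=0$, on $\mathbb R^3$ blows up in finite time from smooth, compactly supported data. The nonlinearity is exactly that of Navier–Stokes, and the blow-up is stable within a finite symmetry class. Hence Lions' exponent $5/4$ is the exact threshold for global regularity in this class of dissipations.

## 1. Introduction

We study
$$\partial_tu+u\cdot\nabla u+\nabla p=-m(D)u,\qquad \operatorname{div}u=0,\qquad x\in\mathbb R^3. \tag{1}$$
Call $m$ *admissible of order $2\alpha$* if $m(\xi)=\nu(\xi)|\xi|^{2\alpha}$, where $\nu\ge1$ is even, smooth on $\mathbb R^3\setminus\{0\}$, and invariant under some nontrivial dilation. Such a $\nu$ is a bounded Mikhlin multiplier. Equation (1) then has the energy identity, Galilean invariance and a discrete scaling symmetry.

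A dyadic decomposition shows that the kernels of $e^{-tm(D)}$ and $e^{-tm(D)}\mathbb P\operatorname{div}$ have $L^1$ norms $O(1)$ and $O(t^{-1/2\alpha})$. For $\alpha>\frac12$, the standard local theory therefore gives a unique maximal solution $u\in C([0,T);H^\infty)$ for divergence-free $H^\infty$ data. If $T<\infty$, it also gives Leray's bound
$$\|u(t)\|_{L^\infty}\ge c\,(T-t)^{-1+1/(2\alpha)}. \tag{2}$$

Let $\sigma$ be the rotation $e_1\mapsto e_2\mapsto e_3\mapsto e_1$. Let $\mathcal X$ be the space of real, divergence-free $H^\infty$ fields with $u(-x)=-u(x)$ and $u(\sigma x)=\sigma u(x)$.

**Theorem 1.** *Let $\frac12<\alpha<\frac54$. There are an admissible symbol $m$ of order $2\alpha$ and a nonempty set $\mathcal U\subset\mathcal X$, open in the $H^3$ topology, such that every solution of (1) with data in $\mathcal U$ has a finite maximal time $T$. These solutions satisfy (2) and*
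$$\sup_{t<T}\|u(t)\|_{\dot B^{5/2-2\alpha}_{2,\infty}}<\infty .$$
*The set $\mathcal U$ contains compactly supported fields. One can take $\nu$ constant outside a set of arbitrarily small relative measure in every dyadic annulus.*

For $\alpha\ge\frac54$, global regularity requires only the lower bound on $m$ [Li, T1]. This gives the following.

**Corollary 2.** *Let $\alpha>\frac12$. Equation (1) is globally regular for all admissible symbols of order $2\alpha$ and all divergence-free $C_c^\infty$ data if and only if $\alpha\ge\frac54$.*

### Previous results

*Regularity.* Tao [T1] extended Lions' theorem to arbitrary multipliers satisfying a logarithmically supercritical lower bound. Barbato, Morandin and Romito [BMR] improved the logarithm on the torus. Below $5/4$, Luo and Titi [LT] proved nonuniqueness of weak solutions, which does not decide whether smooth solutions break down.

*Modified nonlinearities.* Montgomery-Smith [MS] and Gallagher and Paicu [GP] proved blow-up for models without an energy inequality. Gallagher and Paicu concluded that a regularity proof must use the energy estimate or the structure of the nonlinearity. Tao [T2] obtained blow-up with the energy identity for an averaged nonlinearity, and Coiculescu [C] treated such equations for all $\alpha<5/4$. Miller [Mi] kept $u\cdot\nabla u$ but restricted the Leray projection, and obtained blow-up for $\alpha<\frac{\log3}{6\log2}\approx0.264$. For recent shell models, and the problem of embedding them in the true nonlinearity, see [P, CDP].

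*The true nonlinearity.* Unforced Euler blow-up is now known; see [ABC]. For $m=|\xi|^2$, OpenAI [O] proved blow-up with a smooth force, and Lei and Ren [LR] simplified the proof. According to [LR, §1.3], Alpöge and Buckmaster have announced unforced, discretely self-similar blow-up for $m=|\xi|^2$. I have not seen that proof. At $\alpha=1$ it gives a stronger existence statement than Theorem 1.

### What is new

To my knowledge, Theorem 1 is the first unforced blow-up from smooth data with the true nonlinearity and a dissipation of order greater than two. It covers the entire energy-supercritical hyperdissipative range and gives a relatively open set of data. The proof uses none of the blow-up results above.

The function $\nu$ is not radial, and $\sup\nu/\inf\nu$ is very large. The theorem does not settle the case $m=|\xi|^{2\alpha}$, and it does not assert stability outside $\mathcal X$.

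### The mechanism

The viscosity is very large except near a self-similar set of frequencies. At each scale a large wave packet, the *reservoir*, excites a long-wave instability of the kind found by Meshalkin and Sinai [MeS]. The unstable mode grows fastest at the centre of the packet, so it concentrates into a point-like pulse. A chain of strongly damped modes carries this pulse to a higher frequency. There it stirs a rotated copy of the reservoir as a passive scalar and creates the next reservoir. The resulting depletion switches off the instability.

Because the pulse is point-like, the new packet has a universal shape. Its amplitude is given by a one-dimensional map with an attracting fixed point. The idea of a delayed, abrupt transfer, driven by an amplifier and a rotor, is due to Tao [T2].

## 2. Parameters and the amplitude map

Fix an integer $L\ge10$ and put
$$\lambda=2L,\qquad n=2L+2,\qquad \Lambda=\lambda^{2\alpha},\qquad \mu=\Lambda/\lambda>1,\qquad K=\lambda^{3/2}/\mu=\lambda^{5/2-2\alpha}.$$
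Since $\alpha<\frac54$, we may take $L$ so large that $K\ge5$. For $0<\delta\le\frac14$ set
$$q(\theta)=1-\delta(1-\cos\theta)\in[\tfrac12,1],\qquad E_r(\theta)=\int_0^\theta(r^2q^2-1)\,q^{-L}.$$

**Lemma 3.** *There are $\delta\in(0,\frac14)$, a compact interval $I\subset(1,2)$ and a smooth function $\Theta:I\to(0,2\pi)$ such that, for all $r\in I$:*

1. *$E_r>0$ on $(0,\Theta(r))$, $E_r(\Theta(r))=0$, and $r\,q(\Theta(r))<1$;*
2. *$\Psi(r):=K\sqrt{\delta(1-\delta)}\;r\,(1-\cos\Theta(r))$ lies in the interior of $I$.*

*Proof.* Define $R(\theta)\in(1,2)$ by $R^2=\int_0^\theta q^{-L}\big/\int_0^\theta q^{2-L}$. Then $E_r$ has the sign of $r-R$, and $R'$ has the sign of $1-Rq$.

On $(0,\pi]$ we have $Rq<1$, because $q$ decreases there. On $(\pi,2\pi)$, $(Rq)'>0$ wherever $Rq=1$. Hence $R(\theta)q(\theta)<1$ implies $R'>0$ on $(0,\theta]$.

Follow the curve
$$K\sqrt{\delta(1-\delta)}\,(1-\cos\theta)=1,\qquad \pi\le\theta<2\pi,$$
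from its point with $\theta=\pi$ to its point with $\delta=\frac14$. The number $R^{-2}$ is the mean of $q^2$ on $[0,\theta]$ with weight $q^{-L}$. This weight decreases with $q$, so $R^{-2}$ is at most the unweighted mean. At the final point that mean is at most $\frac34$, and therefore
$$Rq\ge\tfrac2{\sqrt3}\bigl(1-\tfrac1{\sqrt3K}\bigr)>1.$$

The derivative $\partial_\theta[R(1-\cos\theta)]$, taken at fixed $\delta$, is positive at the initial point. It is negative at the first point of the curve where $Rq=1$. It thus vanishes at some point $(\delta,\theta_*)$ of the curve where $Rq<1$.

Fix this $\delta$. Let $r_*=R(\theta_*)$, and let $\Theta$ be the local inverse of $R$. Then $\Psi(r_*)=r_*$ and $\Psi'(r_*)=0$. Take $I$ to be a small interval centred at $r_*$. ∎

From now on $c$ and $C$ depend only on $\alpha,L,\delta,I$. We shall choose four more parameters in the order
$$\kappa\ll1,\qquad h\ll1,\qquad \varepsilon\ll1,\qquad M\gg1,$$
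each depending on the preceding ones. A constant such as $C_h$ may depend on the parameters up to and including its subscript. We write
$$\varpi=e^{-1/\kappa},\qquad H=h^{-4n}.$$

## 3. The frequency network

Write a real odd field as $u=i\int w(\xi)e^{ix\cdot\xi}d\xi$, with $w$ real and odd. Equation (1) becomes
$$\partial_tw+mw=Q(w,w),\qquad Q(w,w')(\xi)=\mathbb P_\xi\int\bigl(\xi\cdot w(\xi-\eta)\bigr)w'(\eta)\,d\eta ,$$
where $\mathbb P_\xi$ is the orthogonal projection onto $\xi^\perp$.

Waves at frequencies $p,p'$ with polarizations $v\perp p$ and $v'\perp p'$ produce at $k=p+p'$ the vector
$$\mathbb P_k[(k\cdot v)v'+(k\cdot v')v].$$
This vanishes if $p,p'$ are collinear.

Suppose $p,p'$ lie in the plane $\mathcal P=\{\xi_3=0\}$. Call $\mathbf t_p=(-p_2,p_1,0)/|p|$ the *tangential* polarization and $e_3$ the *normal* one. Direct computation gives
$$
(\mathbf t_p,\mathbf t_{p'})\mapsto\frac{(p\wedge p')(|p'|^2-|p|^2)}{|p||p'||k|}\,\mathbf t_k,\qquad
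(\mathbf t_p,e_3)\mapsto\frac{p\wedge p'}{|p|}\,e_3,\qquad
(e_3,e_3)\mapsto0. \tag{3}
$$

### Carriers

Put $[x,y]=(x,y/\lambda,0)$. There are two basic *large* carriers,
$$k_a=[0,-\lambda]=-e_2,\qquad k_b=[L,1-L].$$
The basic *chain* carriers are
$$k_1=[-1,1],\quad k_2=[-1,2],\quad k_3=[-1,3],\quad k_4=[0,3],$$
$$k_{y+2}=[1,y]\ \ (3\le y\le L),\qquad k_{L+1+x}=[x,L]\ \ (2\le x\le L),\qquad k_n^\pm=[L,L\pm1].$$
The index $n$ always refers to both ends $k_n^\pm$. Put $k_0=[-1,0]$. Each step $\pi_j=k_j-k_{j-1}$ equals $[1,0]$ or $\pm[0,1]$.

Let $S\xi=-\lambda(\xi_2,\xi_1,\xi_3)$, and consider the group
$$\mathcal G=\{\pm\sigma^iS^g:\ 0\le i\le2,\ g\in\mathbb Z\}.$$
The integer $g$ is the *generation*. The *carriers* are the images of the basic carriers under $\mathcal G$. Each is the image of exactly one basic carrier under exactly one group element.

For each basic carrier $k$, choose an orthonormal basis $v_k,v_k^*$ of $k^\perp$, the *primary* and *secondary* polarizations. The primary polarization is normal for $k_a,k_b$ and tangential for chain carriers. Signs will be fixed below. Extend these choices by the orthogonal parts of the elements of $\mathcal G$.

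The points $\pm[1,0]$ and $\pm[0,1]$ are copies of $k_a$, of generations $0$ and $-1$ respectively. Their primary polarizations are *tangential*. The point $Sk_a=[\lambda,0]$ has normal primary polarization. Thus the reservoir acts both as a planar flow and as a passive scalar.

**Lemma 4.** *Up to $\mathcal G$ and rearrangement, every non-collinear relation $p+p'=k$ among carriers is one of the following.*

- *A **link** $k_{j-1}+\pi_j=k_j$, with $1\le j\le n$.*
- *A **transfer** $k_a+k_n^+=k_b$ or $k_b+k_n^-=Sk_a$.*
- *A relation among three chain carriers in $\mathcal P$, all with tangential primary polarization, and at least one of odd index.*

*Proof.* Write the relation as a vanishing sum of three carriers. Each nonzero coordinate of a carrier is uniquely of the form $\pm d\lambda^\ell$ with an integer $1\le d\le L+1$. Call $\ell$ its *level*.

Carriers on an axis have $d\in\{1,3\}$. Every other carrier has exactly two nonzero coordinates, of consecutive levels. If such a carrier lies in $\mathcal P$, its first coordinate has even level and its second has odd level.

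Suppose the three vectors lie in no common coordinate plane. Then each coordinate is nonzero in exactly two of them, with opposite values. This produces three pairwise consecutive levels, which is impossible. We may therefore assume that the vectors lie in $\mathcal P$, and that one is off the axes and of generation $0$.

In a vanishing sum of two or three numbers $\pm d\lambda^\ell$, the lowest level occurs at least twice, and no level exceeds it by more than one. By the parity of the levels, all off-axis members of the relation have generation $0$.

*One off-axis member.* Both its coordinates have $d\in\{1,3\}$. It is $\pm k_1$, $\pm k_3$ or $\pm k_5$, and we obtain link $1$, $4$ or $5$.

*Two off-axis members.* The third vector is $[x,0]$ or $[0,x]$ with $|x|\in\{1,3,\lambda\}$. Inspect the rows and columns of the list of basic carriers and their negatives. Distance $1$ occurs only between consecutive chain points. Distance $\lambda$ occurs only in the two transfers. Distance $3$ never involves $\pm k_b$; in that case the axis carrier is $\pm k_4$ or $\pm Sk_4$, with tangential primary polarization.

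*Three off-axis members.* None is $\pm k_b$, because $|y-x|$ equals $2L-1$ at $k_b$ and is at most $L-1$ on the chain.

Finally, each chain carrier $[x,y]$ occurring here has even index exactly when $x+y$ is odd. Three such carriers cannot sum to zero. ∎

### Coefficients

In each link, $k_{j-1}$ and $\pi_j$ are non-parallel and have different lengths. By (3), their primary polarizations produce a nonzero multiple of $v_{k_j}$. Choose the signs of the $v_{k_j}$ successively so that this multiple is positive. Denote it by $\chi_j$, including an extra factor $\mu^{-1}$ when $\pi_j=\pm[0,1]$.

Let $\chi'$ be the coefficient of the reverse interaction $k_5-[1,0]=k_4$. With $s=3/\lambda$, formula (3) gives
$$\chi'\chi_5=\frac{s^2(1-s^2)}{1+s^2}>0. \tag{4}$$
This sign is the long-wave instability.

The transfer coefficients $\psi_\pm=k_b\cdot v_{k_n^\pm}$ are nonzero. Take $v_{k_a}=e_3$ and $v_{k_b}=(\operatorname{sgn}\psi_+)e_3$. We also record that
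$$|k_b|=|k_n^-|. \tag{5}$$
By (3) and (5), the second transfer produces no secondary polarization at $Sk_a$.

## 4. The symbol, the data and the bootstrap

### Weights

For large carriers put $W=H$ and $\Gamma=1$; in particular $W_0=H$. For $1\le j\le n$ put
$$W_j=\begin{cases}h^{j-n},&j\text{ even},\\ H^{-1}h^{4-n},&j=3,5,\\ H^{-1}h^{j-n},&\text{other odd }j,\end{cases}\qquad \Gamma_j=\frac{HW_{j-1}}{W_j}.$$
For every carrier put $W^*=1/(\Gamma W)$ and $\Phi=\Gamma W^2$. Then
$$\Gamma_4=1,\qquad \Gamma_j\ge h^{-1}\ \ (j\ne4),$$
$$\Phi_1\le hH^2,\qquad \Phi_5=\Phi_4,\qquad \Phi_{j+1}\le h\Phi_j\ \ (j\ne4),\qquad \Phi_n=h^{-1}. \tag{6}$$

### The symbol

For large carriers put $d_k=\kappa$. On the chain put
$$d_4=\kappa^{-1},\qquad d_5=\kappa\chi'\chi_5,\qquad d_n^\pm=\frac{|\psi_\pm|\chi_n^\pm\chi_4}{\gamma_\pm\chi'\kappa\varpi},\qquad d_j=\chi_j\ \text{ otherwise},$$
where
$$\gamma_+=6\pi^2\sqrt\delta,\qquad \gamma_-=6\pi^2\lambda^{-3/2}\sqrt{1-\delta}.$$

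Near a basic carrier $k$, write $\xi=k+\varepsilon\eta$. For a large carrier, the *core* is $|\eta|\le1$ and the *zone* is $|\eta|<1+h$. For a chain carrier they are $|\eta|\le1/h$ and $|\eta|<2/h$. Transport these sets by $\mathcal G$. The zones are disjoint when $\varepsilon$ is small.

Set $m=d_k\Gamma_k$ on each basic core, and $m=M|\xi|^{2\alpha}$ outside all zones. On each basic zone, interpolate between the two with a smooth cutoff. For large $M$ we have $m\ge d_k\Gamma_k$ on that zone. Extend by $m(\gamma\xi)=\Lambda^gm(\xi)$ for $\gamma\in\mathcal G$ of generation $g$.

The function $m/|\xi|^{2\alpha}$ is smooth, positive, even and invariant under dilation by $\lambda^2$. It is constant outside a set of relative measure $O((\varepsilon/h)^3)$. The change $u\mapsto Ru(x,Rt)$ replaces $m$ by $Rm$, which is admissible for large $R$. It therefore suffices to treat this $m$. By uniqueness, the flow preserves $\mathcal X$.

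### Envelopes

Let $k$ be a basic carrier and let $\gamma=\lambda^gO_\gamma\in\mathcal G$, with $O_\gamma$ orthogonal. On the zone, write
$$w(\gamma(k+\varepsilon\eta))=\varepsilon^{-3}\mu^g\lambda^{-3g}\,O_\gamma\bigl[W_k\hat f_{k,g}(\eta)v_k+W_k^*\hat f^*_{k,g}(\eta)v_k^*+\text{a multiple of }k\bigr].$$
Extend $\hat f,\hat f^*$ by zero. By symmetry they depend on $\gamma$ only through $g$. Incompressibility determines the last term, which has relative size $O(\varepsilon/h)$.

The *primary* and *secondary envelopes* are $f(X)=\int\hat f(\eta)e^{i\eta\cdot X}d\eta$ and the analogous $f^*$. They satisfy $f(-X)=\overline{f(X)}$. In the variables of generation $0$, the primary envelope at $\gamma k$ is $\mu^gf_{k,g}(\gamma^{\mathsf T}X)$.

Write $\|\cdot\|$ for the $L^2(dX)$ norm, $\Pi_R$ for the Fourier cutoff to $|\eta|\le R$, and $D_g=\Lambda^{-g}\partial_t$. The main unknowns are
$$a_g=\Pi_1f_{k_a,g},\qquad b_g=\Pi_1f_{k_b,g}.$$

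Let $\varphi(X)$ be the mean of $e^{i\eta\cdot X}$ over the unit ball. Then
$$\Pi_Rf=\frac{R^3}{6\pi^2}\,\varphi(R\,\cdot)*f,\qquad \varphi(0)=1,\qquad \varphi(X)^2\le1-c\min(|X|^2,1). \tag{7}$$

### The ideal chain

In the variables of generation $g$, the core parts of the primary envelopes at $[1,0]$ and $[0,1]$ are $F_g$ and $\mu^{-1}G_g$, where
$$F_g(X)=a_g(OX),\qquad G_g(X)=a_{g-1}(O'X/\lambda)$$
for fixed orthogonal maps $O,O'$. Define $Z_g$ by
$$D_gZ_g=\kappa^{-1}(|F_g|^2-1)Z_g+|F_g|^2G_g^3,\qquad Z_g|_{t=0}=0. \tag{8}$$

Suppressing $g$, define the *ideal chain* by
$$z_0=\overline F,\qquad z_4=\chi_4Z,\qquad d_jz_j=\chi_j\,p_j\,z_{j-1}\quad(j\ne4).$$
Here $p_j$ is $F$, $G$ or $\overline G$ according as $\pi_j$ is $[1,0]$, $[0,1]$ or $-[0,1]$. The choice of the $d_j$ gives
$$D_gz_4+d_4z_4=\chi_4Fz_3+\chi'\overline Fz_5,\qquad |\psi_\pm|z_n^\pm=\gamma_\pm V_g^\pm,$$
where
$$V_g^+=\varpi F_g^LG_g^{L-2}Z_g,\qquad V_g^-=\varpi F_g^LG_g^{L-3}\overline{G_g}\,Z_g. \tag{9}$$

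### The data

Choose $\varphi_0$ with $\hat\varphi_0$ real, smooth and supported in the open unit ball, and with $\|\varphi_0-\varphi\|\le\kappa$. The reference datum has
$$a_0=r_*\varphi_0,\qquad a_{-1}=\tfrac12\varphi_0,\qquad f_{k_j,0}=z_j\quad(j=1,2,3).$$
All other envelope components vanish, as does the part $w^{\rm off}$ of $w$ outside the zones. This datum is a Schwartz field in $\mathcal X$.

Put
$$\|w\|_*=\sup_{g\in\mathbb Z}K^g\|w\|_{L^2(\lambda^g\le|\xi|<\lambda^{g+1})}.$$
This norm is equivalent to the $\dot B^{5/2-2\alpha}_{2,\infty}$ norm of $u$, and is controlled by its $H^3$ norm.

Let $\mathcal U$ be an open $H^3$ ball in $\mathcal X$ about the reference datum. Take it so small that every envelope is initially within $h$ of its reference value, and $\|w^{\rm off}(0)\|_*\le1/M$. By density and averaging over the finite symmetry group, $\mathcal U$ contains compactly supported fields.

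### The bootstrap

Fix a solution with data in $\mathcal U$. Put $\tau_g=0$ for $g\le0$. For $g\ge1$, let $\tau_g\in(0,\infty]$ be the first time at which $\|a_g\|=\sqrt\kappa$. Set
$$\omega=\tfrac12\bigl((\min I)^2-1\bigr).$$
For $T'<T$, consider the following hypotheses on $[0,T']$, for all $g\in\mathbb Z$.

- **(H1)** The large primary envelopes have norm at most $4K\|\varphi\|$.
- **(H2)** $\Lambda^g(T'-\tau_g)\le6/\omega$.
- **(H3)** The primary chain envelopes have norm at most $B_\kappa+1$, and $\|w^{\rm off}\|_*\le1$.
- **(H4)** The secondary envelopes have norm at most $1$.

Here $B_\kappa$ is a bound for the $H^1$ norms of the ideal chain that follows from (H1) and (H2) alone. Such a bound exists for the following reason. The functions $F_g,G_g$ are band-limited and bounded. Before $\tau_g$ we have $|F_g|\le\frac12$, so (8) is damped. After $\tau_g$, only a bounded amount of rescaled time remains.

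We shall show that (H1)–(H4) imply strictly better bounds.

## 5. Reduction to a closed system

In this section and in Section 7, $o_h(1)$ denotes a quantity tending to $0$ as $h\to0$ with $\kappa$ fixed. The convergence is uniform in $g$, $t\le T'$ and $T'$, once $\varepsilon$ and $1/M$ are chosen small enough.

**Lemma 5.** *Assume (H1)–(H4). Then $\|w^{\rm off}\|_*\le C_\varepsilon/M$. Each envelope $f$ at a basic carrier $k$, in generation $g$, satisfies*
$$\Gamma_k^{-1}D_gf+\tilde d_k(D)f=\Pi^{\rm zone}(\text{retained products})+o_h(1)\quad\text{in }L^2. \tag{10}$$
*Here $\tilde d_k\ge d_k$, with equality on the core. The retained products have coefficients independent of $\kappa,h,\varepsilon,M$. Up to $\mathcal G$, they are as follows.*

- **(P1)** *In link $j$, the two incoming primary envelopes drive the primary envelope at $k_j$. Link $5$ also acts in reverse on $k_4$.*
- **(P2)** *In a transfer, the two large primary envelopes drive each other through the primary envelope at $k_n^\pm$.*
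- **(S1)** *In link $j$, the secondary envelope at $k_j$, multiplied by the primary envelope of another member, drives the secondary envelope of the third member. In link $5$, the secondary envelope at $k_4$ also acts in this way.*
- **(S2)** *In a transfer, a large secondary envelope, multiplied by the primary envelope of another member, drives the secondary envelope of the third member. However, the second transfer does not drive the secondary envelope at $Sk_a$.*

*Proof.* **Outside the zones.** Since $\mu>1$ and $K>1$,
$$\|w\|_{L^1(|\xi|<1)}+\|w\|_{L^2(|\xi|>1/\lambda)}\le C\|w\|_*.$$
On the annulus $1\le|\xi|<\lambda$, use $L^1*L^2\subset L^2$ and $L^2*L^2\subset L^\infty$. After rescaling, this gives
$$\bigl\||\xi|^{-2\alpha}Q(w,w')\bigr\|_*\le C\|w\|_*\|w'\|_*. \tag{11}$$
The hypotheses give $\|w\|_*\le C_\varepsilon$. Duhamel's formula on each annulus then gives $\|w^{\rm off}\|_*\le C_\varepsilon/M$. By (11), the effect of $w^{\rm off}$ on each envelope equation tends to zero as $M\to\infty$.

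**Distant generations.** By scaling, consider an output zone of generation $0$. Measure the output in the norm $\varepsilon^{3/2}\|\cdot\|_{L^2(d\xi)}$. The part $w_g$ of $w$ in the zones of generation $g$ satisfies
$$\|w_g\|_{L^1}\le C_h\mu^g,\qquad \varepsilon^{3/2}\|w_g\|_{L^2}\le C_hK^{-g}.$$
At least one input has frequency at least $1/\lambda$.

Interactions involving a generation below $-J$ contribute at most $C_h\mu^{-J}$, by $L^1*L^2\subset L^2$. Those involving a generation above a large $J$ contribute at most $C_hK^{-J}$. Here we use $L^2*L^2\subset L^\infty$ and the volume $C_h\varepsilon^3$ of the output zone. Choose $J$ large, depending on $h$.

Finitely many pairs of carriers remain. For small $\varepsilon$, only exact relations $p+p'=k$ contribute. Freezing the symbol of $Q$ at $k$ and dropping the longitudinal components costs $C_h\varepsilon$. Thus, with error at most $h$ in (10), only the relations of Lemma 4 remain, with the coefficients (3).

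**Sizes of the coefficients.** Put $\mathcal T=W_pW_{p'}W_k$. Up to fixed factors, the normalized coefficients in (10) are
$$\frac{\mathcal T}{\Phi_k}\quad\text{for primary}\times\text{primary}\to\text{primary at }k,$$
$$\frac{\mathcal T}{\Phi_{p'}}\quad\text{for primary}\times\text{secondary at }p'\to\text{secondary}.$$
If any member of the relation is large, Bernstein's inequality bounds the projected product by $C\|f\|\|f'\|$. Otherwise the bound is $Ch^{-3/2}\|f\|\|f'\|$.

In links and three-chain relations, the secondary polarizations are normal. By (3), only the two displayed kinds of term occur. A three-chain relation has a member of odd index, so $\mathcal T\le h^{-3n}/H=h^n$ and all its terms are negligible. Link $j$ has $\mathcal T=\Phi_j$, so (6) leaves exactly (P1) and (S1).

A transfer has $\mathcal T=H^2$. The only potentially large coefficient is $\mathcal T/\Phi_n$. In both displayed cases it multiplies a product of two normal polarizations, which vanishes by (3). Products of two secondary envelopes have coefficient $O(H^{-2})$. What remains is (P2) and (S2), and the exception in (S2) follows from (5). ∎

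**Lemma 6.** *Assume (H1)–(H4). The primary chain envelopes differ from the ideal chain by $o_h(1)$ in $L^2$. The large primary envelopes differ from $a_g,b_g$ by $o_h(1)$. Moreover,*
$$
\begin{aligned}
D_ga_g+\kappa a_g&=-\gamma_+\Pi_1(\overline{V_g^+}\,b_g)+J_g+o_h(1),\\
D_gb_g+\kappa b_g&=\gamma_+\Pi_1(V_g^+a_g)-\gamma_-\Pi_1(\overline{V_g^-}\,\tilde a_{g+1})+o_h(1),
\end{aligned} \tag{12}
$$
*where, with one fixed choice of sign,*
$$\tilde a_{g+1}(X)=\pm\mu\,a_{g+1}(SX),\qquad \pm\mu\Lambda\,J_{g+1}(SX)=\gamma_-\Pi_\lambda(V_g^-b_g)(X).$$

*Proof.* A product of two $L^2$ functions has bounded Fourier transform. The layer $1<|\eta|<1+h$ has volume $O(h)$ and damping at least $\kappa$. By (10), the layer parts of the large primary envelopes are $o_h(1)$.

On the cores, (10) gives $\|D_ga_g\|\le C_\kappa$. Hence $\|z_j\|_{H^1}+\|D_gz_j\|\le C_\kappa$. Put $\epsilon_j=f_{k_j,g}-\Pi_{1/h}z_j$ for $j\ge1$, and $\epsilon_0=0$. These errors are initially $o_h(1)$, and they satisfy
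$$(\Gamma_j^{-1}D_g+\tilde d_j(D))\epsilon_j=\chi_j\Pi^{\rm zone}(p_j\epsilon_{j-1})+o_h(1)\qquad(j\ne4),$$
$$(D_g+\tilde d_4(D))\epsilon_4=\Pi^{\rm zone}(\chi_4F\epsilon_3+\chi'\overline F\epsilon_5)+o_h(1).$$
For $j\ne4$, Duhamel's formula gives
$$\sup_{[0,t]}\|\epsilon_j\|\le\frac{\chi_j}{d_j}\sup_{[0,t]}\|p_j\epsilon_{j-1}\|+o_h(1).$$
Thus $\epsilon_1,\epsilon_2,\epsilon_3=o_h(1)$.

Insert the bound for $\epsilon_5$ into the equation for $\epsilon_4$. Before $\tau_g$, the resulting loop has gain at most $\sup|F|^2\le\frac14$. After $\tau_g$, apply Gronwall's inequality and (H2). This gives $\epsilon_4=o_h(1)$, and then $\epsilon_j=o_h(1)$ for every $j$.

Substitution in (P2) gives (12). The forward and reverse transfer coefficients are opposite because $v_{-p}=-v_p$ and $p\cdot v_p=0$. ∎

Lemmas 5 and 6 improve (H3). We take $h\le\varpi$ so small that the errors in (12) have norm at most $\varpi$.

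## 6. The cascade

In this section $o(1)$ refers to $\kappa\to0$, uniformly in $g$. All statements concern times up to $T'$. When we say that an event occurs by a certain time, we mean that it does so unless $T'$ comes first.

Put $N_g=\varpi\|Z_g\|_{L^1}$. By (H1), each term of (12) containing $V_g^\pm$ has norm at most $CN_g$.

**Lemma 7.** *There is $c_0>0$ with the following property. For $g\ge0$ and $t\le\tau_g+c_0\Lambda^{-g}$,*
$$N_g\le\varpi^{1/2},\qquad \|b_g\|+\|a_{g+1}\|\le\varpi^{1/3}.$$
*In particular, the $\tau_g$ are nondecreasing. For $g<0$, we have $N_g\le\varpi^{1/2}$ throughout, and $a_g,b_g$ stay within $C\kappa$ of their initial values.*

*Proof.* The source in (8) has $L^1$ norm at most $C$. Before $\tau_g$ the equation is damped, and afterwards its growth rate is at most $C/\kappa$. Choose $c_0$ so that $e^{Cc_0/\kappa}\le\varpi^{-1/4}$. This proves the bound on $N_g$.

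Until $\min(\tau_{g+1},\tau_g+c_0\Lambda^{-g})$, the forcing of $b_g$ and $a_{g+1}$ is $O(\varpi^{1/2})$. Their norms are therefore $O(\varpi^{1/2}/\kappa)$. Hence $\tau_{g+1}$ is not reached in this interval.

For the negative generations, (8) is damped as long as $\sup_{g<0}\|a_g\|_{L^\infty}\le\frac34$. By (12) and (H2), their envelopes then change by at most $C\kappa$, so this condition persists. ∎

Say that generation $g\ge0$ is *ready at time $t_g$* if $\tau_g\le t_g\le\tau_g+\sqrt\kappa\,\Lambda^{-g}$ and the following hold.

- **(R1)** $|a_g(0,t_g)|\in I$ and $\|a_g(\cdot,t_g)-a_g(0,t_g)\varphi\|\le\kappa^{1/10}$.
- **(R2)** $\Lambda^g\int_{t_g}^{T'}N_{g-1}\,dt\le\sqrt\kappa$.
- **(R3)** $|a_{g-1}(0,t)|\ge\frac14$ on $[\tau_g,T']$, and $a_{g-1}(0,t)$ varies by at most $\kappa^{1/10}$ on $[t_g,T']$.

By Lemma 7, generation $0$ is ready at time $0$.

**Proposition 8.** *If generation $g$ is ready at $t_g$, then generation $g+1$ is ready at some time*
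$$t_{g+1}\le\tau_g+(2/\omega)\Lambda^{-g},$$
*and*
$$|a_{g+1}(0,t_{g+1})|=\Psi(|a_g(0,t_g)|)+o(1).$$
*The norms of $a_g,b_g$ on $[t_g,T']$, and of $a_{g+1}$ on $[t_g,t_{g+1}]$, are at most $3K\|\varphi\|$.*

*Proof.* Rescale time and relabel so that $g=0$, and drop this index from $a,b,F,G,Z,V^\pm,N$. After relabelling, $\tau_0$ need not be zero. Put
$$A(t)=a(0,t),\qquad \beta(t)=a_{-1}(0,t),\qquad r=|A(t_0)|,\qquad \rho=\kappa^{1/8}.$$
Changing the sign of $a$ or $a_{-1}$ multiplies both $V^\pm$ by a common sign. The change can be absorbed in the signs of $b$ and $\tilde a_1$. We may thus assume $A(t_0)=r$ and $\beta\ge\frac14$.

**Step 1: concentration.** Work on an interval starting at $t_0$ on which
$$A\ge\tfrac14,\qquad \|a-A\varphi\|\le\kappa^{1/20}. \tag{13}$$
The function $|F|^2$ is even. By Bernstein's inequality it is $C^2$-close to $A^2\varphi^2$. Hence (7) gives
$$|F(X)|^2\le A^2-c\min(|X|^2,1). \tag{14}$$
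At all times, evenness and (H1) give $|F(X)|^2=A^2+O(|X|^2)$.

Put $\zeta=Z+\kappa/128$. Then
$$\partial_t\zeta=\kappa^{-1}(|F|^2-1)\zeta+|F|^2\bigl(G^3-\tfrac1{128}\bigr)+\tfrac1{128}.$$
Before $\tau_0$ we have $|F|^2\le\kappa$, so $|Z(X,\tau_0)|\le C\kappa^2$. For $|X|\le\rho$ and $t\ge\tau_0$, we have $G^3=\beta^3+O(\rho)$ with $\beta^3\ge\frac1{64}$.

On this ball, both $\zeta(\tau_0)$ and the source lie in the sector $|\operatorname{Im}z|\le\operatorname{Re}z$. Therefore $\zeta$ stays in that sector. The *pulse mass*
$$P(t)=\varpi\int_{|X|\le\rho}\zeta\,dX$$
is real, positive and comparable to $\varpi\int_{|X|\le\rho}|\zeta|$. It satisfies
$$\kappa P'=(A^2-1+O(\rho^2))P+s(t),\qquad 0\le s(t)\le\varpi. \tag{15}$$

Let $U(s,t)=\exp\bigl(\kappa^{-1}\int_s^t(A^2-1)\bigr)$. For $|X|\le\kappa$, Duhamel's formula gives
$$\operatorname{Re}\zeta(X,t)\ge c\Bigl(\kappa U(\tau_0,t)+\int_{\tau_0}^tU(s,t)\,ds\Bigr)\ge c\kappa\max_{\tau_0\le s\le t}U(s,t).$$
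The last inequality uses $|\partial_sU|\le CU/\kappa$. Integrating over $|X|\le\kappa$, we find
$$\varpi\max_{\tau_0\le s\le t}U(s,t)\le C\kappa^{-4}P(t). \tag{16}$$

Now let $|X|>\rho$. If $t-s\le c_0$, the propagator of (8) from $s$ to $t$ is at most $\varpi^{-1/4}$. In general, (14) and $t_0-\tau_0\le\sqrt\kappa$ bound it by
$$U(s,t)\exp\bigl(C\kappa^{-1/2}-c\kappa^{-3/4}(t-s)\bigr).$$
Both $Z(\tau_0)$ and the source in (8) are bounded in $L^1$. Using (16), we obtain
$$\varpi\int_{|X|>\rho}|Z|\le\kappa^2(1+P),\qquad N\le C(P+\kappa^2). \tag{17}$$

**Step 2: rotation.** Put
$$\Omega=A^L\beta^{L-2}P\asymp P,\qquad \theta(t)=\int_{t_0}^t\Omega .$$
The functions $F,G,a,b,\tilde a_1$ are bounded and Lipschitz, and translation of $\varphi$ is Lipschitz in $L^2$. By (7), (9) and (17), for $f\in\{a,b,\tilde a_1\}$ and $R\in\{1,\lambda\}$,
$$\Pi_R(V^\pm f)=\frac{R^3}{6\pi^2}\,\Omega\,f(0)\,\varphi(R\,\cdot)+O_{L^2}(\rho P+\kappa^2). \tag{18}$$
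The same holds with $\overline{V^\pm}$ in place of $V^\pm$.

For now, impose the further restrictions $\theta\le2\pi$ and $t\le\tau_1+c_0/\Lambda$. The second gives $N_1\le\varpi^{1/2}$ by Lemma 7. Put $B=b(0,t)$ and $Y=\lambda^{-3/2}\tilde a_1(0,t)$. Equations (12) and (18) give
$$A'=-\sqrt\delta\,\Omega B,\qquad B'=\sqrt\delta\,\Omega A-\sqrt{1-\delta}\,\Omega Y,\qquad Y'=\sqrt{1-\delta}\,\Omega B,$$
up to errors whose time integral is $O(\rho)$. Here we used (R2) and (H2).

At $t_0$, both $B$ and $Y$ are $O(\varpi^{1/3})$. Solving this skew-symmetric system, we get
$$A=r\,q(\theta)+O(\rho),\qquad B=r\sqrt\delta\sin\theta+O(\rho),$$
$$|a_1(0,t)|=K|Y|=K\sqrt{\delta(1-\delta)}\;r(1-\cos\theta)+O(\rho). \tag{19}$$
The main terms in (18) are multiples of the appropriate rescalings of $\varphi$. Hence
$$\|a-A\varphi\|\le C\kappa^{1/10},\qquad \|b-B\varphi\|+\|a_1-a_1(0,t)\varphi\|\le C\rho. \tag{20}$$
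Since $rq>\frac12$, these bounds improve (13).

Next integrate (15), using $P\,dt=A^{-L}\beta^{2-L}d\theta$ and (R3). Since $P(t_0)\le C\varpi^{1/2}$, we obtain
$$\kappa P=r^{-L}\beta(t_0)^{2-L}E_r(\theta)+o(1). \tag{21}$$
As $P>0$, Lemma 3 forces $\theta\le\Theta(r)+o(1)<2\pi$. Also $P\le C/\kappa$.

**Step 3: timing.** Fix a small $\theta_0>0$, independent of $\kappa$ and $r\in I$.

While $\theta\le\theta_0$, equation (15) gives $\kappa P'\ge\omega P$, and so $\theta\le C\kappa P$. By (16), $P(t_0)\ge c\kappa^4\varpi$. Thus $P$ reaches $1$ at a time
$$t'\le t_0+(1+o(1))/\omega .$$
Up to this time $\int_{t_0}^t N=O(\kappa)$, so $\|a_1\|=O(\kappa)$. Hence $\tau_1>t'$. Since $P\le C/\kappa$, the angle reaches $\theta_0$ within a further time $O(\kappa\log\frac1\kappa)$.

While $\theta_0\le\theta\le\Theta(r)-\theta_0$, formula (21) gives $P\ge c/\kappa$. This stage lasts $O(\kappa)$.

Afterwards $A^2\le1-c$, by Lemma 3 and (19). By (15), $P$ falls to $1$ within a further time $O(\kappa\log\frac1\kappa)$. Call this time $t_1$.

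Since $t_1-t'=O(\kappa\log\frac1\kappa)$, the restriction $t\le\tau_1+c_0/\Lambda$ has not been reached. By (21), $\theta(t_1)=\Theta(r)+o(1)$. Therefore
$$|a_1(0,t_1)|=\Psi(r)+o(1)\in I.$$
Together with (20), this is (R1) for generation $1$. It also gives $t'<\tau_1<t_1$, so the required bounds on $t_1$ hold.

**Step 4: the pulse stays off.** After $t_1$, drop the extra restrictions of Step 2. As long as $\|a(t)-a(t_1)\|\le\kappa^{1/4}$, condition (13) holds and $A^2\le1-c$. Equations (15) and (17) then give
$$\int_{t_1}^tN\le C\kappa .$$
By (12), (H1) and (R2), $a$ and $b$ change by at most $C\sqrt\kappa$. The condition therefore persists up to $T'$. This proves (R2) and (R3) for generation $1$. The stated norm bounds follow from (19) and (20). ∎

By induction, Lemma 7 and Proposition 8 give
$$\|a_g\|,\ \|b_g\|\le3K\|\varphi\|\qquad\text{on }[0,T'],\text{ for all }g.$$
With Lemma 6, this improves (H1). For $g\ge0$, summing the lengths of the steps gives
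$$T'-\tau_g\le\frac2\omega\sum_{j\ge g}\Lambda^{-j}\le\frac4\omega\Lambda^{-g}.$$
The case $g=0$ implies the same bound for $g<0$. This improves (H2). We now fix $\kappa$ small enough for this section and for the absorption argument below.

## 7. Secondary polarizations and the end of the proof

It remains to improve (H4). The point is that, by (5), secondary polarization is not passed to higher generations at leading order.

**Lemma 9.** *Under (H1)–(H4), all secondary envelopes are $o_h(1)$.*

*Proof.* Let $y_g(t)$ be the supremum over $[0,t]$ of the norms of the secondary envelopes at $k_a,k_b,k_4$ in generation $g$. Throughout this proof, replace $\tau_g$ by $\min(\tau_g,T')$.

Apply Duhamel's formula to (10) for the other chain carriers, from $j=n$ downwards. By (S1) and (S2), their secondary envelopes in generation $g$ have norm at most
$$C\kappa^{-1}(y_g+y_{g+1})+o_h(1). \tag{22}$$
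The factor $\kappa^{-1}$ comes from $d_5$.

The reservoir of generation $g$ occurs in the links of generations $g$ and $g+1$, and in the transfers of generations $g$ and $g-1$. By the exception in (S2), the transfer of generation $g-1$ does not drive its secondary envelope. Hence the three envelopes defining $y_g$ have damping at least $\kappa$ and forcing at most
$$C\kappa^{-1}\vartheta_g\,(y_g+y_{g+1}+y_{g+2})+o_h(1). \tag{23}$$
Here $\vartheta_g$ is the largest norm among $a_{g-1},a_g,a_{g+1}$ and the primary chain envelopes of generations $g$ and $g+1$. We always have $\vartheta_g\le C_\kappa$.

Put
$$Y_i=\sup_gy_g(\tau_{g-2+i})\quad(i\ge0),\qquad Y_\infty=\sup_gy_g(T')\le1.$$
For $g\le2$, we have $y_g(\tau_{g-2})=y_g(0)\le h$. For $g>2$ and $t\le\tau_{g-2}$, Lemmas 6 and 7 give
$$\vartheta_g\le C\kappa^{-1}\varpi^{1/3}+o_h(1)\le\kappa^3.$$
Since the $\tau_g$ are nondecreasing, (23) gives $Y_0\le C\kappa Y_0+o_h(1)$. Thus $Y_0=o_h(1)$.

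For $t\ge\tau_{g-2}$, (23) now gives
$$y_g(t)\le o_h(1)+C_\kappa\Lambda^g\int_{\tau_{g-2}}^t(y_g+y_{g+1}+y_{g+2})\,ds. \tag{24}$$
By (H2), $\Lambda^g(T'-\tau_{g-2})\le C$. If $i\ge1$ and $t\le\tau_{g-2+i}$, then $y_{g+1}(t)$ and $y_{g+2}(t)$ are at most $Y_{i-1}$. Gronwall's inequality gives
$$Y_i\le C_\kappa Y_{i-1}+o_h(1).$$
Hence $Y_i=o_h(1)$ for every fixed $i$.

Finally, split the integral in (24) at $\tau_{g-2+i}$ and use (H2) again:
$$Y_\infty\le o_h(1)+C_\kappa Y_i+C_\kappa\Lambda^{-i}Y_\infty .$$
Choose $i$, depending only on $\kappa$, so that the last term can be absorbed. Then $Y_\infty=o_h(1)$, and (22) handles the remaining envelopes. ∎

*Proof of Theorem 1.* With $\kappa$ fixed, choose $h$, then $\varepsilon$, then $M$, and finally the ball $\mathcal U$. The parameter $\varepsilon$ may be taken as small as we wish, which gives the assertion about $\nu$.

The quantities in (H1), (H3) and (H4) are continuous in time, uniformly in $g$, because $w$ is continuous in $\|\cdot\|_*$. On a compact subinterval of $[0,T)$, the $H^3$ bound makes the envelopes tend to zero uniformly as $g\to+\infty$. Only finitely many positive $\tau_g$ lie in such an interval. Thus $\sup_g\Lambda^g(T'-\tau_g)_+$ is also continuous in $T'$.

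All four hypotheses hold strictly at $T'=0$, and Sections 5–7 improve each of them. They therefore hold for every $T'<T$. Taking $g=0$ in (H2) gives
$$T\le6/\omega<\infty .$$
The other hypotheses give $\sup_{t<T}\|w(t)\|_*<\infty$, which is the stated Besov bound. The lower bound (2) follows from the local theory. ∎
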